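\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{On the small dispersion limit of the focusing modified Korteweg--de Vries equation with arbitrary step-like initial data}
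\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the limit $\ep\to0$ of the focusing modified Korteweg--de Vries equation $q_t+6q^2q_x+\ep^2q_{xxx}=0$ for every bounded real initial profile that approaches constants $c_\pm$ at $\pm\infty$ in the $L^2$ sense. Although the Lax operator is not self-adjoint, no condition on smoothness, shape, sign or spectrum is needed, and the data may carry any perturbation that tends to zero in $L^2$. We prove that:
\begin{itemize}
\item $q$ and $q^2$ converge weakly at all times, and a single integral equation determines both limits;
\item wherever this equation produces finitely many bands, the oscillations are those of a finite-gap wave modulated according to the Whitham equations. This is so everywhere for piecewise constant profiles, and off a countable set at each time for analytic profiles without zeros;
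\item for $\ep=1$ and any $c_\pm$, every $H^1$ perturbation of a step resolves as $t\to\infty$, in mean square and up to phase, into the dispersive shock, contact and rarefaction waves predicted by modulation theory.
\end{itemize}
\end{abstract}

\section{Introduction}

This paper concerns the focusing modified Korteweg--de Vries (MKdV) equation with small dispersion,
\begin{equation}\label{mkdv}
q^\ep_t+6(q^\ep)^2q^\ep_x+\ep^2q^\ep_{xxx}=0,\qquad q^\ep(x,0)=q_0^\ep(x),\qquad x\in\R,\ t\ge0,
\end{equation}
for real data that tend to constants $c_\pm$ as $x\to\pm\infty$. The constants are arbitrary, so decaying data are included. We describe the solution as $\ep\to0$, before and after wave breaking. The long-time problem is a special case. Indeed, if $q$ is a step-like solution with $\ep=1$, then $q(x/\ep,t/\ep)$ solves \eqref{mkdv} with data that converge to a pure step.

Modulation theory predicts that breaking produces slowly varying periodic or multiphase waves whose parameters obey the Whitham equations \cite{Wh,GP,DO,FFM}. For the KdV equation, Lax and Levermore \cite{LL} found the weak limit for single-hump data, after replacing the data by a nearby reflectionless potential. The oscillations were then described in \cite{Ve,DVZ}. For the Benjamin--Ono equation, G\'erard \cite{Ge} obtained the weak limit for all data in $L^2\cap L^\infty$ from an explicit formula. In both cases the Lax operator is self-adjoint.

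The Zakharov--Shabat operator associated with \eqref{mkdv} is not self-adjoint. It has complex eigenvalues, which correspond to breathers, and its spectrum is very sensitive to perturbations when $\ep$ is small. The equation also has modulationally unstable periodic waves \cite{DO}. The work closest to ours is that of Ercolani, Jin, Levermore and MacEvoy \cite{EJLM}. They considered smooth positive single-lobe profiles, replaced them by the multisoliton built from the WKB eigenvalues, and found the weak limits of $q^2$ and of the higher conserved densities. The same replacement is made in \cite{KMM} for the focusing nonlinear Schr\"odinger equation with analytic data. The direct scattering problem for multi-humped potentials is treated in \cite{HK}. We know of no result after breaking for general unmodified data, or for general data that change sign.

The long-time step problem was analysed by Riemann--Hilbert methods in \cite{KM,GM}. Grava and Minakov \cite{GM} proved that for $c_->c_+\ge0$ the solution splits into solitons, breathers, radiation and a dispersive shock wave. They assume that the data converge exponentially to $c_\pm$ and have generic spectrum. For other values of $c_\pm$, modulation theory also predicts rarefaction waves and trigonometric contact waves \cite{Ma,EHS}.

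We work under the following condition only. Fix a smooth function $\chi$ equal to $c_\pm$ for $\pm x\ge1$.

\begin{assumption}\label{ass}
The profile $q_0$ is real, $|q_0|\le M$ for some $M>0$, and $q_0-\chi\in L^2(\R)$. The data $q_0^\ep\in\chi+H^1(\R)$ are real and $\|q_0^\ep-q_0\|_{L^2}\to0$.
\end{assumption}

No uniform bound on $q_0^\ep$ in $H^1$ or $L^\infty$ is required. The solutions are global (Appendix~\ref{app}).

Let $\HH=\{\Re\ka>0\}$ and $\theta=\ka x-4\ka^3t$. For $\ka\in\HH$ put
\[
h_0(y;\ka)=\int_0^y\Re\sqrt{\ka^2-q_0(y')^2}\dd y',\qquad
Gn(\ka)=\int_0^M\log\Big|\frac{\ka+\eta}{\ka-\eta}\Big|\,n(\eta)\dd\eta,
\]
where the root has nonnegative real part. The kernel of $G$ is the Green function of $\HH$. For $\ka>0$ put
\[
\nu_0(y;\ka)=\frac1\pi\int_0^y\frac{\ka\,1_{\{|q_0|>\ka\}}}{\sqrt{q_0^2-\ka^2}}\dd y',\qquad
\mu_0(y;\ka)=\frac1\pi\int_0^y\frac{\ka\,1_{\{|q_0|>\ka\}}\sgn q_0}{\sqrt{q_0^2-\ka^2}}\dd y'.
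\]
These are the WKB densities of solitons between $0$ and $y$, counted without and with their polarity. For almost every $\ka$ they are continuous in $y$, and $h_0+\nu_0$ is strictly increasing in $y$. The function $h_0$ is continuous and satisfies $h_0(y;\ka)=y\Re\ka-G\nu_0(y;\cdot)(\ka)$.

The limit is governed by the following equation for a function $Y(\ka)=Y(x,t;\ka)$:
\begin{equation}\label{main}
h_0(Y(\ka);\ka)+\int_0^M\log\Big|\frac{\ka+\eta}{\ka-\eta}\Big|\,\nu_0(Y(\eta);\eta)\dd\eta=\ka x-4\ka^3t
\quad\text{for a.e. }\ka>0.
\end{equation}
One may think of $Y(\ka)$ as the initial position of the soliton with parameter $\ka$ that is at $x$ at time $t$. Given $Y$, we set
\begin{equation}\label{hnumu}
\nu(x,t;\ka)=\nu_0(Y;\ka),\qquad \mu(x,t;\ka)=\mu_0(Y;\ka),\qquad h(x,t;\ka)=\Re\theta-G\nu .
\end{equation}

\begin{theorem}\label{thm:weak}
Let Assumption~\ref{ass} hold.
\begin{itemize}
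\item[(a)] For all $x\in\R$ and $t\ge0$, equation \eqref{main} has a measurable solution that is bounded on bounded sets. It is unique up to null sets.
\item[(b)] Locally uniformly in $x_1,x_2\in\R$ and $t\ge0$,
\begin{align}
\lim_{\ep\to0}\int_{x_1}^{x_2}q^\ep(x,t)\dd x&=\pi\int_0^M\big(\mu(x_2,t;\ka)-\mu(x_1,t;\ka)\big)\dd\ka,\label{limq}\\
\lim_{\ep\to0}\int_{x_1}^{x_2}q^\ep(x,t)^2\dd x&=4\int_0^M\ka\big(\nu(x_2,t;\ka)-\nu(x_1,t;\ka)\big)\dd\ka.\label{limq2}
\end{align}
In particular, $q^\ep(\cdot,t)$ converges weakly in $L^2_{loc}$ for every $t$.
\item[(c)] For $t>0$ and $\ka>0$, the function $Y$ has a version that is continuous in $(x,t,\ka)$, strictly decreasing in $\ka$ and strictly increasing in $x$.
\end{itemize}
\end{theorem}

To describe the oscillations, call $(\Sigma,s)$ a \emph{signed spectrum} of genus $g$ if
\[
\Sigma=\bigcup_{j=0}^g[a_j,b_j],\qquad 0=a_0\le b_0\le a_1<b_1\le\dots\le a_g<b_g,\qquad a_1>0,
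\]
and $s$ equals a sign $s_j$ on the $j$-th band. Two bands may touch only if their signs differ. In Section~\ref{sec:model} we attach to $(\Sigma,s)$ a family $\cT(\Sigma,s)$ of quasi-periodic finite-gap profiles $Q(X)$, parametrised by a $g$-dimensional torus. For $g=0$ it consists of the constant $s_0b_0$. For $g=1$ and $s_1=1$ it consists of the translates of
\begin{equation}\label{per}
q_{per}(X;\beta_1,\beta_2,\beta_3)=-\beta_1-\beta_2-\beta_3+
\frac{2(\beta_2+\beta_3)(\beta_1+\beta_3)}{\beta_2+\beta_3-(\beta_2-\beta_1)\,\mathrm{cn}^2\big(\sqrt{\beta_3^2-\beta_1^2}\,X\,\big|\,m\big)},
\end{equation}
where $(\beta_1,\beta_2,\beta_3)=(s_0b_0,a_1,b_1)$ and the modulus is given by $m^2=(\beta_2^2-\beta_1^2)/(\beta_3^2-\beta_1^2)$.

Let $\gamma_\Sigma$ and $\gamma^*_\Sigma$ be the continuous functions on $\overline\HH$ that are harmonic in $\HH\setminus\Sigma$, vanish on $\Sigma\cup\ii\R$, and equal $\Re\ka+o(1)$ and $4\Re\ka^3+o(1)$ at infinity. They are the real parts of the Abelian integrals of quasi-momentum and quasi-energy. We write $\gamma_\Sigma=\Re\ka-G\rho_\Sigma$, so that $\rho_\Sigma$ is the density of states.

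For $t>0$, the bands at $(x,t)$ are the parts of the curve $\ka\mapsto(Y(\ka),\ka)$ that lie below the graph of $|q_0|$. Precisely, let $\Sigma_\pm$ be the set of $\ka>0$ for which there is $\delta>0$ with $\pm q_0\ge\ka+\delta$ almost everywhere near $Y(x,t;\ka)$. Define $\Gamma$ in the same way by $|q_0|\le\ka-\delta$. These three sets are open. We say that $(x,t)$ has \emph{finite genus} if they cover $(0,\infty)$ up to a finite set. In that case the closures of $\Sigma_+$ and $\Sigma_-$ form a signed spectrum $(\Sigma,s)$.

\begin{theorem}\label{thm:osc}
Let Assumption~\ref{ass} hold, and let $(x,t)$ have finite genus, with signed spectrum $(\Sigma,s)$.
\begin{itemize}
\item[(a)] For nonreal $\ka$, the function $h$ is locally Lipschitz in $(x,t)$, and at the given point
\[
\partial_xh=\gamma_\Sigma,\qquad\partial_th=-\gamma_\Sigma^*.
\]
Hence the Whitham equations $\partial_t\gamma_\Sigma+\partial_x\gamma^*_\Sigma=0$, in the form of \cite{FFM}, hold weakly in every open set where almost all points have finite genus.
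\item[(b)] For every $\Lambda>0$,
\[
\lim_{\delta\to0}\ \limsup_{\ep\to0}\ \frac1\delta\int_{x-\delta}^{x+\delta}\ \inf_{Q\in\cT(\Sigma,s)}\int_0^\Lambda|q^\ep(x'+\ep X,t)-Q(X)|^2\dd X\dd x'=0 .
\]
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:genus}
Let $t>0$.
\begin{itemize}
\item[(a)] If $q_0$ is piecewise constant with $n$ jumps, then every $(x,t)$ has finite genus, and $g\le n$.
\item[(b)] If $q_0$ is real analytic, then $(x,t)$ has finite genus for all but countably many of the $x$ with $q_0(Y(x,t;0+))\ne0$. If $q_0$ has no zeros, this covers all but countably many $x$.
\end{itemize}
\end{theorem}

We now specialise to the step. By the symmetry $q\mapsto-q$ we may take $c_-\ge0$. Put $c=\min(c_-,|c_+|)$, and let
\[
W_2(\beta_1,\beta_2,\beta_3)=2(\beta_1^2+\beta_2^2+\beta_3^2)+\frac{4(\beta_2^2-\beta_1^2)(\beta_2^2-\beta_3^2)}{\beta_2^2-\beta_3^2+(\beta_3^2-\beta_1^2)\mathrm E(m)/\mathrm K(m)}
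\]
be the middle Whitham speed, where $\mathrm K$ and $\mathrm E$ are the complete elliptic integrals. Define a profile $Q_\xi$ region by region:
\begin{itemize}
\item Left constant region, $\xi<-6c_-^2$: $Q_\xi=c_-$.
\item Contact region, $-6c_-^2<\xi<12c^2-6c_-^2$: if $c_+>0$, then $Q_\xi=c_-$. If $c_+<0$, then $Q_\xi=q_{per}(\cdot\,;-k,k,c_-)$ with $k=\sqrt{(\xi+6c_-^2)/12}$.
\item Dispersive shock region, present if $c_->|c_+|$, $12c_+^2-6c_-^2<\xi<4c_-^2+2c_+^2$: $Q_\xi=q_{per}(\cdot\,;c_+,k,c_-)$, where $k\in(|c_+|,c_-)$ solves $\xi=W_2(c_+,k,c_-)$.
\item Rarefaction region, present if $c_-<|c_+|$, $6c_-^2<\xi<6c_+^2$: $Q_\xi=\sgn(c_+)\sqrt{\xi/6}$.
\item Right constant region, all larger $\xi$: $Q_\xi=c_+$.
\end{itemize}

\begin{corollary}\label{cor:step}
Let $q$ solve \eqref{mkdv} with $\ep=1$ and any real datum in $\chi+H^1(\R)$. Then for every $\Lambda>0$,
\[
\lim_{t\to\infty}\frac1t\int_{|x|<\Lambda t}\ \inf_{X_0\in\R}\int_0^\Lambda|q(x+X,t)-Q_{x/t}(X+X_0)|^2\dd X\dd x=0 .
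\]
\end{corollary}

\begin{remark}
The modified data of \cite{EJLM} play no special role: all $L^2$ approximations of $q_0$ give the same limit. If $c_\pm=0$, the flow extends continuously to $L^2$ \cite{HKV}, so one may take $q_0^\ep=q_0$ for any $q_0\in L^2\cap L^\infty$. On the other hand, we obtain no phases and no rates, and individual solitons and breathers are invisible in our statements. For the data it covers, \cite{GM} gives this finer information. We also leave open whether almost every point has finite genus when $q_0$ is merely smooth.
\end{remark}

\begin{example}
The function $Y$ depends only on $|q_0|$, and so does the limit of $q^2$. For $q_0=-c\sgn x$, the limit of $q^2$ is therefore $c^2$ everywhere. In the cone $|x|<6c^2t$ the limit of $q$ is $\sqrt{2c^2-x/(3t)}-c$, the mean of the contact wave.
\end{example}

The proof uses no inverse scattering. We study $\ep\log\|\Phi\|$, where $\Phi$ is the transfer matrix of the Lax pair between two points of the $(x,t)$ plane. This quantity is subharmonic in $\ka$, and for fixed $\ka$ it is a distance. In the limit it becomes the distance in a tree, in which the initial line is a geodesic. Without self-adjointness, a later point could lie on a side branch. The main step, Lemma~\ref{lem:key}, shows that the distance to the geodesic is subharmonic even across the spectrum, and this forces it to vanish. The sign of $q$ is recovered from a rotation number. The oscillations are then identified by an exact sum-of-squares identity, Proposition~\ref{prop:cal}.

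Several ingredients come from elsewhere. Subharmonicity of Lyapunov exponents and rotation numbers are standard in the theory of ergodic operators \cite{CS,JM}. The comparison with all points of the initial line resembles Kruzhkov's method \cite{Kr}. Equation \eqref{main} extends the Lax--Levermore variational conditions, and it has the form of the integral equations of generalized hydrodynamics \cite{DSY,HD}; see \cite{AN} for a recent derivation for the Toda lattice. Section~\ref{sec:model} combines a Neumann-type system \cite{Mo} with the idea that finite-gap tori, and invariant Lagrangian graphs in general, solve a minimum problem \cite{La,Mat}. The squaring argument in Section~\ref{sec:genus} follows \cite{DKM}.

Section~\ref{sec:prel} contains the a priori bounds and the analysis at $t=0$. Section~\ref{sec:model} constructs the model waves. Section~\ref{sec:weak} proves the weak limit, Section~\ref{sec:osc} treats the oscillations, and Section~\ref{sec:step} treats the step.

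\section{Preliminaries}\label{sec:prel}

By Appendix~\ref{app} we may assume that $q^\ep-\chi$ is a smooth function of $t$ with values in the Schwartz class. We take $\ep\le1$ and write $q$ for $q^\ep$. Points $(x,t)$ are denoted by $P$, the origin by $O$, and a real number $y$ also stands for the point $(y,0)$. A tilde denotes subtraction of $c_\pm$ on the half-line $\R_\pm$. We put
\[
K=4M,\qquad\Omega=\{\ka\in\HH:|\ka|>K\}.
\]

\subsection{Subharmonic functions}

We write $\fm[u]=\Delta u/2\pi$ for the Riesz measure, and use the following standard facts \cite[Chapter 3]{Ho}. A sequence of subharmonic functions that is locally bounded above, and does not tend to $-\infty$, has a subsequence converging in $L^1_{loc}$ to a subharmonic function $u$. Along it the Riesz measures converge vaguely, and the upper limit is at most $u$ everywhere. A finite maximum of functions of the form ``subharmonic plus continuous'' is the limit of its means over small discs. Therefore an almost everywhere identity between such functions holds everywhere.

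\begin{lemma}\label{lem:D}
Let $u$ be finite and subharmonic in $\HH$, with $u(\bar\ka)=u(\ka)$. Let $Du\ge0$ be the density of the absolutely continuous part of the restriction of $\fm[u]$ to $(0,\infty)$. Then
\[
\frac{u(\ka+\ii\delta)-u(\ka)}{\pi\delta}\to Du(\ka)\qquad(\delta\downarrow0)
\]
locally in measure on $(0,\infty)$. If $\fm[u]$ is carried by the real axis, the convergence holds almost everywhere.
\end{lemma}

\begin{proof}
Locally $u$ is a logarithmic potential plus a harmonic function. By symmetry, the quotient equals
\[
\int\frac1\delta\,\mathcal K\Big(\frac{\ka-\zeta}\delta\Big)\dd\fm(\zeta)+O(\delta),\qquad\mathcal K(z)=\frac1{2\pi}\log|1+z^{-2}|,
\]
with the integral taken over a compact set. On $\R$ the kernel is even, positive, decreasing in $|z|$, and has integral one. So the part of $\fm$ on the axis contributes $Du$ in the limit, almost everywhere. The norm $\|\mathcal K(\cdot+\ii b)\|_{L^1(\R)}$ is bounded in $b$ and tends to zero as $|b|\to\infty$. By dominated convergence, the contribution of the rest of $\fm$ tends to zero in $L^1$.
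\end{proof}

We extend $D$ linearly to differences of subharmonic functions. For instance $Dh_0(y)=\nu_0(y)$. Next, put
\[
\cJ_r(u)=\frac{2r}\pi\int_{-\pi/2}^{\pi/2}u(re^{\ii\vartheta})\cos\vartheta\dd\vartheta .
\]
If $f=f_1\ka^{-1}+f_3\ka^{-3}+\cdots$ has real coefficients and converges for $|\ka|>M$, then $\cJ_r(\Re f)=f_1$ for $r>K$, and $|\Re f|\le C\Re(1/\ka)$ in $\Omega$. In particular $\cJ_r(Gn)=2\int\eta\, n\dd\eta$.

\begin{lemma}\label{lem:J}
(a) If $u\ge0$ is superharmonic in $\Omega$, then $\cJ_r(u)\le\liminf_{\ka\to+\infty}\ka u(\ka)$ for $r>K$.

(b) If $u\ge0$ is subharmonic in $\HH$, continuous in $\overline\HH$ and zero on $\ii\R$, then $u(\ka)\le Cr^{-2}\cJ_r(u)\Re\ka$ for $|\ka|\le r/2$, with an absolute constant $C$.
\end{lemma}

\begin{proof}
Compare $u$ with the Poisson integral of its values on the semicircle, outside the semicircle in (a) and inside it in (b). By odd reflection, the kernel in both cases is
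\[
\frac{2r\,\big|r^2-|\ka|^2\big|\,\Re\ka\,\cos\vartheta}{\pi\,|re^{\ii\vartheta}-\ka|^2\,|re^{\ii\vartheta}+\bar\ka|^2}.\qedhere
\]
\end{proof}

\subsection{Lax pair and transfer matrices}

Let $\sigma_1,\sigma_3$ be the Pauli matrices and $J=\sigma_3\sigma_1$. Equation \eqref{mkdv} is the compatibility condition of
\begin{align}
\ep\Phi_x&=(\ka\sigma_3+qJ)\Phi,\label{laxx}\\
\ep\Phi_t&=-\big[(4\ka^3+2\ka q^2)\sigma_3+(4\ka^2q+2q^3+\ep^2q_{xx})J+2\ep\ka q_x\sigma_1\big]\Phi.\notag
\end{align}
The spectral variable of \cite{GM} is $\ii\ka$. Let $\Phi(P,P';\ka)$ be the solution that equals the identity at $P=P'$. It is entire in $\ka$ with determinant one. It is real for real $\ka$ and unitary for imaginary $\ka$. Hence
\[
\ell^\ep(P,P';\ka)=\ep\log\|\Phi(P,P';\ka)\|
\]
is nonnegative, subharmonic, invariant under $\ka\mapsto\bar\ka$, and zero on $\ii\R$. It is symmetric in $P,P'$ and satisfies the triangle inequality.

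For $\ka\ge0$, let $\varphi(P;\ka)$ be the continuous angle with $\varphi(O;\ka)=0$ such that the first column of $\Phi(P,O;\ka)$ has direction $(\cos\varphi,-\sin\varphi)$. Then
\begin{equation}\label{prufer}
\ep\varphi_x=q-\ka\sin2\varphi .
\end{equation}
At a fixed time, its increment $[\varphi]_I$ over an interval $I$ satisfies
\begin{equation}\label{rot}
\Big|\ep[\varphi]_I-\int_Iq\Big|\le\ka|I|,\qquad \ep\big|[\varphi]_I\big|\le\frac\pi{4\ka}\int_Iq^2+\pi\ep .
\end{equation}
For the second bound, note that \eqref{prufer} gives $q^2\ge4\ka\ep\varphi_x\sin2\varphi$. Hence $q^2\ge\pm4\ka\ep\varphi_x\max(\pm\sin2\varphi,0)$, and we integrate.

\begin{lemma}\label{lem:transfer}
(a) For any four points,
\[
\ell^\ep(P,P')+\ell^\ep(P_1,P_2)\le\max\{\ell^\ep(P,P_1)+\ell^\ep(P',P_2),\ \ell^\ep(P,P_2)+\ell^\ep(P',P_1)\}+C\ep .
\]
(b) If $\ell^\ep(P,P')\to\ell$ in $L^1_{loc}(\HH)$, then for $0<\ka_1<\ka_2$,
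\[
\limsup_{\ep\to0}\ \ep\Big|\big[\varphi(P;\ka)-\varphi(P';\ka)\big]_{\ka=\ka_1}^{\ka=\ka_2}\Big|\le\pi\,\fm[\ell]([\ka_1,\ka_2]).
\]
\end{lemma}

\begin{proof}
(a) Apply the identity $f\det(f_1,f_2)=f_1\det(f,f_2)-f_2\det(f,f_1)$ to rows $f,f_1,f_2$ of $\Phi(P,P')$, $\Phi(P_1,P')$ and $\Phi(P_2,P')$. Up to sign, the three determinants run over the entries of $\Phi(P_1,P_2)$, $\Phi(P,P_2)$ and $\Phi(P,P_1)$.

(b) Two real solutions that are parallel at one point are parallel everywhere. So the angles through which they turn between $P'$ and $P$ differ by less than $\pi$. Thus, for every real unit vector $v$, the vector $\Phi(P,P';\ka)v$ turns through the angle in brackets, up to $2\pi$, as $\ka$ goes from $\ka_1$ to $\ka_2$. For every real unit vector $w$, each half-turn gives a zero of $w^T\Phi v$.

Let $\tilde\ell^\ep$ be the mean of $\ep\log|w^T\Phi v|$ over $v$ and $w$. Its Riesz measure is $\ep$ times the mean counting measure of the zeros. So the quantity to be estimated is at most $\pi\fm[\tilde\ell^\ep]([\ka_1,\ka_2])+C\ep$. For $f\in\mathbb C^2$, the mean of $\log|w^Tf|$ is $\log(\max_\pm|f_1\pm\ii f_2|/2)=\log|f|+O(1)$. Hence $\tilde\ell^\ep=\ell^\ep+O(\ep)$, and $\fm[\tilde\ell^\ep]\to\fm[\ell]$ vaguely.
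\end{proof}

\subsection{Jost solutions and a priori bounds}

For $|c|\le M$ and $\ka\in\HH\setminus(0,M]$, let $\lambda=\sqrt{\ka^2-c^2}$ and $S=\exp\big(-\frac14\sigma_1\log\frac{\ka+c}{\ka-c}\big)$. The substitution $\psi=Sf$ turns \eqref{laxx} into
\begin{equation}\label{diag}
\ep f_x=\Big[\Big(\lambda-\frac c\lambda(q-c)\Big)\sigma_3+\frac\ka\lambda(q-c)J\Big]f .
\end{equation}
Write $\lambda_\pm,S_\pm$ when $c=c_\pm$, and put $e_-=(1,0)^T$, $e_+=(0,1)^T$. The Jost solutions $\psi_\pm(P;\ka)$ of the Lax pair are fixed by
\[
\psi_\pm=(S_\pm e_\pm+o(1))\exp\frac1\ep\Big\{\mp\lambda_\pm\big(x-(4\ka^2+2c_\pm^2)t\big)+\frac{c_\pm}{\lambda_\pm}\int_{\R_\pm}\tilde q_0^\ep\Big\},\qquad x\to\pm\infty .
\]
The last term in the exponent makes the estimates below independent of the $L^1$ norm of $\tilde q_0^\ep$. Put
\[
U_\pm^\ep=\ep\log|\psi_\pm|,\qquad a(\ka)=\det(\psi_-,\psi_+).
\]

We recall the usual consequences of the Volterra equations for fixed $\ep$ and Schwartz perturbations (cf.\ \cite[Section 2]{GM}). The functions $\psi_\pm$ are holomorphic in $\Omega$ and continuous in $\overline\Omega$. They have unit length for imaginary $\ka$, and $\psi_\pm e^{\pm\theta/\ep}=e_\pm+O(1/\ka)$ at infinity. The determinant $a$ does not depend on $P$. As $\ka\to+\infty$,
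\begin{equation}\label{trace}
U_\pm^\ep\pm\theta=-\frac{\cM_\pm}{2\ka}+O(\ka^{-2}),\qquad\ep\log|a|=-\frac{\cM_-+\cM_+}{2\ka}+O(\ka^{-2}),
\end{equation}
where
\[
\cM_-(x,t)=\int_{-\infty}^x(q^2-c_-^2)+c_-^2x-3c_-^4t-2c_-\int_{\R_-}\tilde q_0^\ep .
\]
The quantity $\cM_+$, like every statement on $\psi_+$, is obtained from the symmetry $(x,t,\psi)\mapsto(-x,-t,\sigma_1\psi)$. Evaluating at $O$ gives $\cM_-+\cM_+=\|\tilde q_0^\ep\|_{L^2}^2$. Expressing $\Phi$ through $\psi_\pm$ gives
\begin{equation}\label{sandwich}
\max_\pm\frac{|\psi_\pm(P)|}{|\psi_\pm(P')|}\le\|\Phi(P,P')\|\le\frac{|\psi_-(P)||\psi_+(P')|+|\psi_+(P)||\psi_-(P')|}{|a|}.
\end{equation}

\begin{lemma}\label{lem:tail}
For $y\le0$ and $\ka\in\Omega$,
\[
U_-^\ep(y;\ka)\le\Re\Big(\lambda_-y+\frac{c_-}{\lambda_-}\int_y^0\tilde q_0^\ep\Big)+C\Big(\ep+\int_{-\infty}^y|\tilde q_0^\ep|^2\Big)\Re\frac1\ka .
\]
\end{lemma}

\begin{proof}
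Use \eqref{diag} with $c=c_-$. Put $\tau=|f_2|/|f|\le1$ and $b=|c|\Re(1/\lambda)+|\Im(\ka/\lambda)|$. Then
\[
\ep(\log|f|)_x-\Re\Big(\lambda-\frac c\lambda(q-c)\Big)\le-2\tau^2\Re\lambda+2\tau b\,|q-c|\le\frac{b^2(q-c)^2}{2\Re\lambda}.
\]
In $\Omega$ we have $\Re\lambda\ge\frac12\Re\ka$ and $b+\log\|S\|\le C\Re(1/\ka)$. Integrate from $-\infty$ to $y$.
\end{proof}

In particular, $U_\pm^\ep(O)$ and $\ep\log|a|$ are at most $C\Re(1/\ka)$. Apply Lemma~\ref{lem:J}(a) to $C\Re(1/\ka)-\ep\log|a|$ and use \eqref{trace}. This gives
\begin{equation}\label{Ja}
\cJ_r(\ep\log|a|)\ge-\tfrac12\|\tilde q_0^\ep\|_{L^2}^2,\qquad r>K.
\end{equation}

\begin{proposition}\label{prop:apriori}
For $P$ in a bounded set, $|\cM_\pm(P)|\le C$ and
\[
\ell^\ep(P,O;\ka)\le C_r\Re\ka\quad(|\ka|\le r),\qquad U_\pm^\ep(P;\ka)\pm\Re\theta\le C\Re\frac1\ka\quad(\ka\in\Omega).
\]
The constants depend only on the set, on $M$, and on a bound for $\|\tilde q_0^\ep\|_{L^2}$. In particular, $q(\cdot,t)$ is bounded in $L^2_{loc}$, locally uniformly in $t$.
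\end{proposition}

\begin{proof}
Let $N$ be the maximum of $\ell^\ep(P,O)$ on the half-disc $|\ka|\le K$. The subharmonic functions $U_\pm^\ep(P)\pm\Re\theta$ vanish on the imaginary axis and at infinity. On $|\ka|=K$ they are at most $N+C$, so the same bound holds in $\Omega$. By \eqref{sandwich},
\[
\ell^\ep(P,O)\le N+C+|\Re\theta|-\ep\log|a|\quad\text{in }\Omega .
\]
By \eqref{Ja}, this gives $\cJ_r(\ell^\ep)\le4rN/\pi+C_r$. Lemma~\ref{lem:J}(b) now yields $N\le CKN/r+C_r$, where $C$ is absolute. Choosing $r$ large, we get $N\le C$.

A second use of Lemma~\ref{lem:J}(b) gives the bound on $\ell^\ep$. That bound implies the one on $U^\ep_\pm$ for $|\ka|=K$, and hence in $\Omega$. By \eqref{trace}, both $\cM_\pm$ are then bounded below. Their sum is bounded, so both are bounded. Finally, $\partial_x\cM_-=q^2$.
\end{proof}

\subsection{Direct scattering}

Define
\[
\alpha_\pm(\ka)=\Re\int_{\R_\pm}\Big(\sqrt{\ka^2-q_0^2}-\lambda_\pm+\frac{c_\pm}{\lambda_\pm}\tilde q_0\Big)\dd y .
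\]
For $|\ka|>M$ the integrand is odd in $\ka$ and is $O(\tilde q_0^2)$. Its leading term at infinity is $-\tilde q_0^2/2\ka$. Hence
\[
|\alpha_\pm|\le C\Re\frac1\ka\ \text{ in }\Omega,\qquad\cJ_r(\alpha_\pm)=-\frac12\int_{\R_\pm}\tilde q_0^2 .
\]

\begin{proposition}\label{prop:wkb}
In $L^1_{loc}(\Omega)$ we have $\ep\log|a|\to\alpha_-+\alpha_+$ and $U_\pm^\ep(y)\to\alpha_\pm\mp h_0(y)$. In $L^1_{loc}(\HH)$ we have $\ell^\ep(y,y')\to|h_0(y)-h_0(y')|$.
\end{proposition}

\begin{proof}
\emph{Upper bounds.} Fix $\ka\in\HH\setminus(0,M]$ and $y<y'$. Approximate $q_0$ in $L^1(y,y')$ by a step function bounded by $M$. On a step of height $c$, equation \eqref{diag} gives $\ep(\log|f|)_x\le\Re\lambda+C_\ka|q-c|$. The changes of basis between steps cost $O(\ep)$. Therefore
\begin{equation}\label{upper}
\limsup_{\ep\to0}\ell^\ep(y,y')\le h_0(y')-h_0(y).
\end{equation}
For $\ka\in\Omega$, combine this with $U_-^\ep(y)\le\ell^\ep(y,-R)+U_-^\ep(-R)$ and Lemma~\ref{lem:tail}, and let $R\to\infty$. We obtain $\limsup U_\pm^\ep(y)\le\alpha_\pm\mp h_0(y)$. Since $\ep\log|a|\le U_-^\ep(y)+U_+^\ep(y)$, also $\limsup\ep\log|a|\le\alpha_-+\alpha_+$.

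\emph{Lower bounds.} The function $\ep\log|a|-\alpha_--\alpha_+$ is bounded above, and its upper limit is nonpositive. By \eqref{Ja} and the $L^2$ convergence of the data, the lower limit of its mean $\cJ_r$ is nonnegative. So it tends to zero in $L^1_{loc}(\Omega)$. The inequality $\ep\log|a|\le U_-^\ep(y)+U_+^\ep(y)$ then forces both $U_\pm^\ep(y)$ to converge to their upper bounds.

Let $\ell$ be a limit point of $\ell^\ep(y,y')$. By \eqref{upper}, the function $h_0(y')-h_0(y)-\ell$ is nonnegative and superharmonic in the connected set $\HH\setminus(0,M]$. By the left side of \eqref{sandwich} it vanishes in $\Omega$. Hence it vanishes identically.
\end{proof}

\section{Model problems}\label{sec:model}

In this section $\ep=1$, the space variable is $X$, and a signed spectrum $(\Sigma,s)$ is fixed.

\subsection{The finite-gap torus}

Put $z=\ka^2$ and $z_j=a_j^2$. Define $p_0$, of sign $s_0$, and constants $\hat E_j$ by
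\[
\cR(z):=(z-b_0^2)\prod_{j=1}^g\frac{z-b_j^2}{z-z_j}=z-p_0^2-z\sum_{j=1}^g\frac{\hat E_j}{z-z_j}.
\]
Then $\hat E_j\ge0$, with equality exactly when $b_{j-1}=a_j$. For $\ka$ inside a band, $\cR<0$. For $\varphi\in(\R/\pi\mathbb Z)^g$ and $p\in\R^g$, let $L=\ka L_3\sigma_3+\ka L_1\sigma_1+L_2J$, where
\[
L_3=1+\sum_{j=1}^g\frac{a_jp_j\sin2\varphi_j}{z-z_j},\qquad L_1=\sum_{j=1}^g\frac{a_jp_j\cos2\varphi_j}{z-z_j},\qquad L_2=p_0+z\sum_{j=1}^g\frac{p_j}{z-z_j}.
\]
The double poles of $\det L$ cancel, and
\begin{equation}\label{det}
-\det L=z(L_1^2+L_3^2)-L_2^2=z-p_0^2-z\sum_{j=1}^g\frac{E_j}{z-z_j},\qquad E_j=p_j(\cC p+d)_j .
\end{equation}
Here $d_j=2p_0-2a_j\sin2\varphi_j$, $\cC_{jj}=1$, and
\[
\cC_{ji}=2\,\frac{z_j-a_ia_j\cos2(\varphi_i-\varphi_j)}{z_j-z_i}\qquad(i\ne j).
\]

\begin{lemma}\label{lem:graph}
For each $\varphi$ there is a unique $p=p(\varphi)$ with $E_j=\hat E_j$ and $s_jp_j>0$ for $1\le j\le g$. It is smooth in $\varphi$, and the form $\sum p_j\,\mathrm d\varphi_j$ is closed. Inside the $j$-th band, $L_2$ has sign $s_j$.
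\end{lemma}

\begin{proof}
\emph{Step 1: the matrix $\cC$.} Since $\cC_{ij}+\cC_{ji}=2$, we have $p^T\cC p=(\sum p_j)^2$. Moreover,
\begin{equation}\label{hom}
p_j(\cC p)_j=0\ \text{ for all }j\quad\Longrightarrow\quad p=0 .
\end{equation}
Indeed, the part of \eqref{det} that is quadratic in $p$ then reads $z(L_1^2+(L_3-1)^2)=(L_2-p_0)^2$. For $z<0$ this forces $L_2=p_0$, so $p=0$. It follows that $\cC+\mathcal D$ is invertible for every diagonal matrix $\mathcal D\ge0$: a null vector $v$ satisfies $v^T\mathcal Dv=0$, hence $\mathcal Dv=0$, hence $\cC v=0$.

\emph{Step 2: uniqueness and smoothness.} The equations are $(\cC p+d)_j-\hat E_j/p_j=0$. Their Jacobian has the form $\cC+\mathcal D$. The difference of two solutions in the same orthant is annihilated by a matrix of the same form. So the solution is unique, and smooth if it exists. Inside a band $L_2^2\ge-\cR>0$, and the sign of $L_2$ can be read off at the lower end of the band.

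\emph{Step 3: existence.} Suppose first that all $\hat E_j>0$. Replace $\cC$ by $\cC_\tau=(1-\tau)\cC+\tau I$, $0\le\tau\le1$. For $\tau=1$ the equations decouple, and each has one root of each sign. The Jacobian is invertible for all $\tau$. Solutions stay bounded. Otherwise a limit of $p/|p|$ would satisfy $p_j(\cC_\tau p)_j=0$ for all $j$; summing over $j$ gives $\tau=0$, which contradicts \eqref{hom}. They also stay away from $p_j=0$. So the solution continues to $\tau=0$.

If some bands touch, lower the corresponding $b_{j-1}$ slightly and pass to the limit, using the same bound. In the limit $L_2$ still has sign $s_j$ in the $j$-th band. Near a point of contact $z_j$, we have $L_2^2\ge-\cR\ge\mathrm{const}>0$, while $L_2$ changes sign. So $L_2$ has a pole there, that is, $p_j\ne0$.

\emph{Step 4: closedness.} Use the bracket $\{\varphi_j,p_j\}=1$, and write $L_i=L_i(z)$ and $\check L_i=L_i(\check z)$. Partial fractions give $\{L_i,\check L_i\}=0$ and
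\[
\{L_3,\check L_1\}=2\frac{L_2-\check L_2}{\check z-z},\qquad
\{L_3,\check L_2\}=2\check z\frac{L_1-\check L_1}{\check z-z},\qquad
\{L_1,\check L_2\}=-2\check z\frac{L_3-\check L_3}{\check z-z}.
\]
With $W=L_3\check L_1-L_1\check L_3$, these relations give
\[
\{\det L,\det\check L\}=\frac{8z\check z}{\check z-z}\big[W(L_2-\check L_2)+W\check L_2-WL_2\big]=0 .
\]
So the $E_j$ are in involution. Their differentials are independent along the graph of $p(\varphi)$, which is therefore Lagrangian.
\end{proof}

Put $F=p_0+\sum_{j\ge1}p_j$. The Hamiltonian
\[
H=\frac12\Big(p_0^2+\sum E_j\Big)=\frac12F^2-\sum a_jp_j\sin2\varphi_j
\]
is constant on the torus $p=p(\varphi)$. Its flow
\begin{equation}\label{flow}
\varphi_j'=F-a_j\sin2\varphi_j,\qquad p_j'=2a_jp_j\cos2\varphi_j
\end{equation}
preserves the torus, and is quasi-periodic there by the Liouville--Arnold theorem. We define $\cT(\Sigma,s)$ as the set of functions $Q(X)=F(\varphi(X))$ obtained from these trajectories. From \eqref{flow} we get $L_3'=2QL_1$, $L_1'=2L_2-2QL_3$ and $L_2'=2zL_1$. Equivalently,
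\begin{equation}\label{stat}
L'=[\ka\sigma_3+QJ,L].
\end{equation}
Thus $Q$ is a finite-gap potential whose spectral curve is that of $\sqrt{\cR(\ka^2)}$.

Let $g=1$ and $s_1=1$, and take $\beta_i$ as in \eqref{per}. Then $p_0=\beta_1\beta_3/\beta_2$ and $2H=\beta_1^2+\beta_3^2-\beta_2^2$. Eliminating $\varphi_1$ gives
\[
(Q')^2=-\big[(Q-\beta_2)^2-(\beta_3-\beta_1)^2\big]\big[(Q+\beta_2)^2-(\beta_3+\beta_1)^2\big].
\]
The function $Q$ is not constant, because $2\varphi_1'=p_1+\hat E_1/p_1>0$. Also $Q>p_0\ge\beta_1+\beta_2-\beta_3$. So $Q$ oscillates between the two largest roots, and it is a translate of \eqref{per}.

\subsection{Mean values}

A bar denotes the mean over $X$. Put
\[
\omega(\ka)=\pi\int_\ka^\infty s\,\rho_\Sigma\dd\eta,\qquad \mathcal N=4\int_0^\infty\eta\,\rho_\Sigma\dd\eta .
\]

\begin{lemma}\label{lem:means}
For $Q\in\cT(\Sigma,s)$ we have $\overline{Q^2}=\mathcal N$ and $\overline Q=\omega(0)$. For $\ka>0$, the solutions of \eqref{prufer} with $q=Q$ have mean slope $\omega(\ka)$.
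\end{lemma}

\begin{proof}
Let $\ka$ lie in the closed first quadrant, away from the points $a_j,b_j$. Take the branch $\sqrt\cR\sim\ka$, which equals $\ii\sqrt{-\cR}$ on the bands. The projection $\Pi=\frac12(I+L/\sqrt\cR)$ and its $\ka$-derivative are bounded in $X$. Let $\Phi=\Phi(X,0)$. By \eqref{stat}, $T:=\Phi\Pi(0)=\Pi(X)\Phi$. Duhamel's formula and the identity $\Pi\sigma_3\Pi=(\ka L_3/\sqrt\cR)\Pi$ give
\begin{equation}\label{dT}
\partial_\ka T=\Big(\int_0^X\frac{\ka L_3}{\sqrt\cR}\Big)T+\partial_\ka\Pi(X)\,T+T\,\partial_\ka\Pi(0).
\end{equation}
For imaginary $\ka$ the matrix $\Phi$ is unitary. Inside a band, solutions preserve the definite form $\psi^TJL\psi$. In both cases $\log\|T\|$ is bounded in $X$. Integrating \eqref{dT} from the imaginary axis, we find
\[
X^{-1}\log\|T\|\to\Re w(\ka),\qquad w'=\ka\,\overline{L_3}/\sqrt\cR,
\]
where $\Re w=0$ on the imaginary axis and on the bands. The function $\Re w$ is locally bounded. It extends evenly and harmonically across the gaps, where $w'$ is real. By the formula for $H$, we have $w'=1+\overline{Q^2}/(2\ka^2)+O(\ka^{-4})$. Hence $\Re w=\gamma_\Sigma$ and $\overline{Q^2}=\mathcal N$. The same argument for $I-\Pi$ gives the exponent $-\gamma_\Sigma$, so $X^{-1}\log\|\Phi\|\to\gamma_\Sigma$.

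Inside a band, let $v=(1,v_2)^T$ span the range of $\Pi$. Then $\Im v_2=\sqrt{-\cR}/(L_2+\ka L_1)$ has sign $s$. Write $\Phi v(0)=e^{\phi}v(X)$. The real part of this solution has angle $s\Im\phi+O(1)$. By \eqref{dT}, $\partial_\ka\phi=Xw'+o(X)$, and $\Im w'=-\pi\rho_\Sigma$. So on compact subintervals of the open bands, the $\ka$-increments of $\varphi/X$ converge to those of $\omega$.

Lemma~\ref{lem:transfer}(b), with $\ep=1/X$, shows that the increments over the gaps and near the band ends are negligible. For $\ka>\sup|Q|$ the angle is bounded. This proves the last claim. Letting $\ka\to0$ in the first inequality of \eqref{rot} gives $\overline Q=\omega(0)$.
\end{proof}

\subsection{A sum-of-squares identity}

The next proposition shows that $g+2$ mean values single out the torus among all real potentials.

\begin{proposition}\label{prop:cal}
There are constants $I_1,\dots,I_g$ and a smooth function $\mathcal W$ on the torus with the following property. If $q\in L^2_{loc}$ is real and $\ep\partial_x\varphi_j=q-a_j\sin2\varphi_j$ for $1\le j\le g$, then
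\[
\tfrac12\big(q-F(\varphi)\big)^2=\tfrac12(q^2-\mathcal N)-p_0\big(q-\omega(0)\big)-\sum_{j=1}^gI_j\big(\ep\partial_x\varphi_j-\omega(a_j)\big)-\ep\partial_x\mathcal W(\varphi).
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:graph} we can write $\sum p_j\,\mathrm d\varphi_j=\sum I_j\,\mathrm d\varphi_j+\mathrm d\mathcal W$. The formula for $H$ gives
\[
\ep\sum p_j(\varphi)\,\partial_x\varphi_j=q(F-p_0)+H-\tfrac12F^2 .
\]
This is the claimed identity up to an additive constant that does not depend on $q$ or $\ep$. To find the constant, take $\ep=1$ and $q=Q\in\cT(\Sigma,s)$, with the angles of \eqref{flow}. The left side vanishes, and the right side has mean zero by Lemma~\ref{lem:means}. So the constant is zero.
\end{proof}

\section{Small dispersion asymptotics: proof of Theorem~\ref{thm:weak}, parts (a) and (b)}\label{sec:weak}

Fix finitely many points $P$. We allow them to depend on $\ep$ and converge, which gives the local uniformity in (b). By Propositions~\ref{prop:apriori} and~\ref{prop:wkb}, any sequence $\ep\to0$ has a subsequence along which the following limits exist in $L^1_{loc}$:
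\[
\ell^\ep(P,P')\to\ell(P,P')\ \text{ in }\HH,\qquad U_\pm^\ep(P)-\alpha_\pm\to u_\pm(P)\ \text{ in }\Omega .
\]
Here $P$ and $P'$ run over the chosen points and all rational $y$. The functions $u_\pm$ are subharmonic. Since $|a|\le|\psi_-||\psi_+|$, they satisfy
\begin{equation}\label{ubounds}
u_-+u_+\ge0,\qquad u_\pm\pm\Re\theta\le C\Re\frac1\ka .
\end{equation}
By \eqref{sandwich} and Proposition~\ref{prop:wkb},
\begin{equation}\label{outer}
\ell(P,y)=\max\{u_--h_0(y),\ u_++h_0(y)\}\quad\text{in }\Omega .
\end{equation}
We shall identify all limits independently of the subsequence.

\subsection{The distance to the initial line}

For a positive integer $R$, put
\[
A_R=\ell(P,-R)+h_0(-R),\qquad B_R=\ell(P,R)-h_0(R).
\]
Then $A_R+B_R=\ell(P,-R)+\ell(P,R)-\ell(-R,R)\ge0$. In a tree, this is twice the distance from $P$ to the segment $[-R,R]$.

\begin{lemma}\label{lem:key}
The function $A_R+B_R$ is subharmonic in all of $\HH$.
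\end{lemma}

\begin{proof}
Its Riesz measure is a positive measure minus the measure $(\nu_0(R)-\nu_0(-R))\,\mathrm d\ka$ on the real axis. So it suffices to prove that $DA_R+DB_R\ge0$ almost everywhere.

For rational $|y|\le R$, we have
\[
\ell(P,y)=\max\{A_R-h_0(y),\ B_R+h_0(y)\}\quad\text{in }\HH .
\]
The lower bound is the triangle inequality, and the upper bound is Lemma~\ref{lem:transfer}(a) with $P_1=-R$, $P_2=R$. Choose a sequence $\delta\downarrow0$ along which Lemma~\ref{lem:D} holds almost everywhere for all these countably many functions. The normal derivative of a maximum of two functions equals the normal derivative of one of them. Since $D\ell(P,y)\ge0$, for almost every $\ka$ we get
\[
DA_R-\nu_0(y)\ge0\qquad\text{or}\qquad DB_R+\nu_0(y)\ge0 .
\]
This holds for all rational $y\in[-R,R]$, and by continuity for all $y\in[-R,R]$. Each alternative defines a closed set of $y$. The first holds at $y=-R$, where it reads $D\ell(P,-R)\ge0$. The second holds at $y=R$. Since $[-R,R]$ is connected, both hold at some $y$. Adding them proves the claim.
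\end{proof}

\subsection{Derivation of the integral equation}

Fix $r>K$. By \eqref{ubounds}, $|u_\pm|\le C_r\Re\ka$ for $K<|\ka|<2r$. In $\Omega$ we also have $\pm h_0(\pm R)\ge\frac12R\Re\ka$. So if $R$ is large, depending only on $r$ and on a bound for $P$, then \eqref{outer} gives
\[
A_R=u_-,\qquad B_R=u_+\qquad(K<|\ka|<2r).
\]
Hence $A_R+B_R\le Cr^{-2}\Re\ka$ on $|\ka|=r$, with $C$ independent of $r$. This function tends to zero at the imaginary axis, by Proposition~\ref{prop:apriori}. By Lemma~\ref{lem:key} the bound holds in the whole half-disc. Letting $r\to\infty$, we find that $u_-+u_+=0$ in $\Omega$. A second use of the maximum principle gives $A_R+B_R=0$ for $|\ka|<r$.

Thus $u_-=-u_+$ is harmonic in $\Omega$. It extends to a function $h$ on $\HH$, given for $|\ka|<r$ by
\begin{equation}\label{hdef}
h=h_0(-R)+\ell(P,-R)=h_0(R)-\ell(P,R).
\end{equation}
The first expression is upper semicontinuous and the second is lower semicontinuous, so $h$ is continuous. They also show that $\fm[h]=\nu\,\mathrm d\ka$ for some function $\nu$ on $(0,M)$, and that
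\[
h_0(-R)\le h\le h_0(R),\qquad\nu_0(-R)\le\nu\le\nu_0(R)\qquad(|\ka|<r).
\]
By \eqref{ubounds}, $h-\Re\theta\to0$ at infinity. The maximum principle gives $h=\Re\theta-G\nu$. For $P=y$ we have $h=h_0(y)$. The triangle inequality and Lemma~\ref{lem:transfer}(a), again with $\pm R$, now give
\begin{equation}\label{dist}
\ell(P,P')=|h(P)-h(P')|\quad\text{in }\HH .
\end{equation}

In particular $|h-h_0(y)|$ is subharmonic. By Lemma~\ref{lem:D}, for almost every $\ka>0$,
\[
(h-h_0(y))(\nu-\nu_0(y))\ge0
\]
for all rational $y$, and hence for all $y$. For $\ka<r$, choose $Y\in[-R,R]$ with $h_0(Y)+\nu_0(Y)=h+\nu$. At $y=Y$ the two factors have sum zero, so both vanish. Thus $Y$ solves \eqref{main}, and $h,\nu$ are as in \eqref{hnumu}.

Let $\tilde Y$ be another solution that is bounded on bounded sets, and put $n=\nu_0(Y)-\nu_0(\tilde Y)$. Then $G|n|$ is bounded. Since $h_0$ and $\nu_0$ both increase with $y$,
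\[
\int n\,Gn\dd\ka=-\int n\,\big(h_0(Y)-h_0(\tilde Y)\big)\dd\ka\le0 .
\]
The Green energy is positive definite, so $n=0$. Then $h_0(Y)=h_0(\tilde Y)$, and $Y=\tilde Y$ almost everywhere. This proves (a), and shows that $h$ does not depend on the subsequence.

\subsection{The limit of $q^2$}

Lemma~\ref{lem:J}(a), Proposition~\ref{prop:apriori} and \eqref{trace} give $\cM_\pm\ge-2\cJ_r(U_\pm^\ep\pm\Re\theta)$. The function in parentheses is bounded above and converges to $\alpha_\pm\pm G\nu$. By Fatou's lemma,
\[
\liminf_{\ep\to0}\cM_\pm(P)\ge\int_{\R_\pm}\tilde q_0^2\mp4\int_0^M\ka\,\nu(P;\ka)\dd\ka .
\]
The sum $\cM_-+\cM_+=\|\tilde q_0^\ep\|_{L^2}^2$ converges to the sum of the right sides. So each $\cM_\pm$ converges to its lower bound. Since $\partial_x\cM_-=q^2$, this proves \eqref{limq2}.

\subsection{The limit of $q$}

Apply Lemma~\ref{lem:transfer}(b) to the pairs $(P,-R)$ and $(O,-R)$, and use \eqref{hdef}. In the limit, the increments of $\ep\varphi(P;\ka)$ over subintervals of $(0,r)$ are bounded by the integrals of $2\pi(\nu_0(R)-\nu_0(-R))$. So along a further subsequence, for every $\ka>0$,
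\[
\ep\varphi(P;\ka)-\ep\varphi(P;K)\to\pi\int_\ka^\infty\hat\mu(P;\eta)\dd\eta ,
\]
where $\hat\mu$ is integrable and vanishes on $(M,\infty)$. By the same lemma, \eqref{dist} and Lemma~\ref{lem:D},
\begin{equation}\label{lip}
|\hat\mu(P)-\hat\mu(P')|\le D\ell(P,P')\le|\nu(P)-\nu(P')|\quad\text{a.e.}
\end{equation}

Let $I$ be an interval at a fixed time. The limit points of $\ep[\varphi(\ka)]_I$ are the same for all $\ka\ge K$. By \eqref{rot} they are $O(1/\ka)$, so they vanish. Therefore
\begin{equation}\label{limrot}
\ep[\varphi(\ka)]_I\to\pi\int_\ka^\infty[\hat\mu]_I\dd\eta\quad(\ka>0),\qquad\int_Iq\to\pi\int_0^\infty[\hat\mu]_I\dd\eta .
\end{equation}
The second limit follows from the first by \eqref{rot}.

It remains to prove that $\hat\mu=\mu$. Take first $t=0$ and an interval $I$ with rational ends. Both $[\hat\mu]_I$ and $[\mu_0]_I$ are bounded in modulus by $[\nu_0]_I$, and both have integral $\frac1\pi\int_Iq_0$. The integral of $[\nu_0]_I$ is $\frac1\pi\int_I|q_0|$. Comparing both functions with $\pm[\nu_0]_I$, we get
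\[
\pi\big\|[\hat\mu]_I-[\mu_0]_I\big\|_{L^1}\le2\Big(\int_I|q_0|-\Big|\int_Iq_0\Big|\Big).
\]
Sum over a partition of the interval between $0$ and $y$, and let the mesh tend to zero. The right side tends to zero, so $\hat\mu(y)=\mu_0(y)$ for rational $y$.

Now \eqref{lip} gives $|\hat\mu(P)-\mu_0(y)|\le|\nu(P)-\nu_0(y)|$ for almost every $\ka$ and all $y$. Taking $y=Y(P;\ka)$ yields $\hat\mu=\mu$. This proves \eqref{limq}.\qed

\section{The oscillatory region: proofs of Theorem~\ref{thm:weak}(c) and Theorems~\ref{thm:osc} and~\ref{thm:genus}}\label{sec:osc}

\subsection{The curve $Y$}

By \eqref{dist} and the maximum principle, every component of the set $\{h(P)\ne h(P')\}\subset\HH$ is unbounded. We use this fact twice. Let $t>0$.

\emph{Monotonicity in $\ka$.} Let $v=h(P)-h_0(y)$ with $y$ rational. On a large quarter circle,
\[
\frac{v(re^{\ii\vartheta})}{\cos\vartheta}=4tr^3(3-4\cos^2\vartheta)+O(r),\qquad\partial_\vartheta v=12tr^3\sin3\vartheta+O(r).
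\]
So $v$ changes sign exactly once for $0\le\vartheta<\pi/2$, from negative to positive.

Discard a null set of $\ka$, and suppose that $\ka_1<\ka_2<r$ and $Y(\ka_1)<y<Y(\ka_2)$. At $\ka_1$, the numbers $v$ and $Dv$ are nonpositive and not both zero. By Lemma~\ref{lem:D}, $v<0$ on a vertical segment above $\ka_1$. Likewise $v>0$ on a vertical segment above $\ka_2$. Continue these segments to the circle $|\ka|=r$ inside $\{v<0\}$ and $\{v>0\}$ respectively, and reflect the paths into the upper quadrant. The two paths are disjoint, but their ends interlace on the boundary of the quarter disc. This is impossible, so $Y$ has a nonincreasing version.

If $Y$ were equal to a constant $y$ on an interval, then $h(P)-h_0(y)$ would be harmonic there with zero Cauchy data. It would vanish identically, which is false for $t>0$. So $Y$ is strictly decreasing.

\emph{Monotonicity in $x$.} For $x_1<x_2$, the function $h(x_2,t)-h(x_1,t)$ is positive for large $|\ka|$. Hence it is nonnegative everywhere, and by \eqref{dist} it is subharmonic. So $h$ and $\nu$ are nondecreasing in $x$, and therefore so is $Y$.

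\emph{Continuity in $\ka$ and strict monotonicity in $x$.} Suppose that $Y$ jumps from $y_2$ down to $y_1$ at some $k>0$. Put
\[
\gamma=\tfrac12\big(h_0(y_2)-h_0(y_1)\big),\qquad v=h-h_0(y_1)-\gamma .
\]
Or suppose that $Y(x_1,t;k)=Y(x_2,t;k)=y$ with $x_1<x_2$. Then put
\[
\gamma=\tfrac12\big(h(x_2,t)-h(x_1,t)\big),\qquad v=h(x_1,t)-h_0(y)+\gamma .
\]
In both cases $\gamma$ is subharmonic, and it is positive and harmonic off the axis. We have $v\ge\gamma$ and $Dv\ge D\gamma$ on $(0,k)$, while $v\le-\gamma$ and $Dv\le-D\gamma$ on $(k,\infty)$. In particular $\gamma(k)=0$, and
\[
0\ge\frac{v(k+\delta)-v(k-\delta)}{2\delta}=\int_0^M\frac1{2\delta}\log\Big|\frac{k-\eta+\delta}{k-\eta-\delta}\Big|\,Dv(\eta)\dd\eta+O(1).
\]
The integrand is nonnegative. Fatou's lemma gives $\int D\gamma/|k-\eta|\dd\eta<\infty$. By dominated convergence,
\[
\gamma(k+\ii\delta)=\frac12\int_0^M\log\Big(1+\frac{\delta^2}{(k-\eta)^2}\Big)D\gamma(\eta)\dd\eta+O(\delta^2)=o(\delta).
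\]
This contradicts Hopf's lemma, so neither case occurs.

\emph{Continuity in $P$.} Let $P_n\to P$. The functions $Y(P_n;\cdot)$ are monotone and uniformly bounded on bounded sets. By dominated convergence, every pointwise limit of a subsequence solves \eqref{main} at $P$. By Helly's theorem and uniqueness, $Y(P_n;\cdot)\to Y(P;\cdot)$. The convergence is locally uniform because the limit is continuous. This proves Theorem~\ref{thm:weak}(c).\qed

\subsection{Proof of Theorem~\ref{thm:osc}}

(a) Let $v=h(P')-h(P)$, let $v_0=\Re(\theta(P')-\theta(P))$, and let $N$ be the maximum of $|v|$ for $|\ka|\le K$. By the maximum principle, $|v-v_0|\le N+C|P'-P|$ in $\Omega$. Since $|v|$ is subharmonic, Lemma~\ref{lem:J}(b) gives $N\le CKN/r+C_r|P'-P|$. As in Proposition~\ref{prop:apriori}, we conclude that
\[
|v|\le C_r|P'-P|\Re\ka\quad(|\ka|\le r),\qquad|v-v_0|\le C|P'-P|\Re\frac1\ka\quad(\ka\in\Omega).
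\]
This proves the Lipschitz bound.

Now let $P$ have finite genus, and let $P'\to P$ with $(P'-P)/|P'-P|\to(n_1,n_2)$. By continuity of $Y$, the following holds for $P'$ close to $P$. On a given compact subset of $\Gamma$, we have $\nu(P')=\nu(P)$. On a given compact subset of $\Sigma_\pm$, we have
\begin{equation}\label{onband}
v=0,\qquad\mu(P')-\mu(P)=\pm\big(\nu(P')-\nu(P)\big).
\end{equation}
So every limit point of $v/|P'-P|$ is locally bounded, is harmonic off the axis and across $\Gamma$, and vanishes on $\Sigma_\pm\cup\ii\R$. At infinity it equals $\Re(n_1\ka-4n_2\ka^3)+o(1)$. The finitely many remaining points do not affect the maximum principle for bounded functions. Hence the limit is $n_1\gamma_\Sigma-n_2\gamma_\Sigma^*$, which proves (a).

(b) Let $I=[x-\delta,x+\delta]$. By (a), $[h]_I/|I|\to\gamma_\Sigma$ boundedly on bounded sets as $\delta\to0$. So the nonnegative densities $[\nu]_I/|I|$ converge vaguely to $\rho_\Sigma$ on $(0,\infty)$. Applying $\cJ_r$ shows that their first moments converge too. By \eqref{onband} and $|[\mu]_I|\le[\nu]_I$, we also get
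\[
\frac\pi{|I|}\int_\ka^\infty[\mu]_I\dd\eta\to\omega(\ka)\qquad(\ka>0).
\]
Use \eqref{limq2}, \eqref{limrot} and \eqref{rot}, and let first $\ep\to0$ and then $\delta\to0$. The averages over $I$ of $q^2$, $\ep\partial_x\varphi(\cdot\,;a_j)$ and $q$ tend to $\mathcal N$, $\omega(a_j)$ and $\omega(0)$ respectively. Proposition~\ref{prop:cal}, with $\varphi_j=\varphi(\cdot\,;a_j)$, gives
\begin{equation}\label{defect}
\lim_{\delta\to0}\lim_{\ep\to0}\frac1{|I|}\int_I\big(q-F(\varphi)\big)^2\dd x'=0 .
\end{equation}

On the window $x'+\ep X$, $0\le X\le\Lambda$, the angles solve the first equation of \eqref{flow} with the forcing $q-F(\varphi)$. Let $Q\in\cT(\Sigma,s)$ come from the unforced trajectory with the same initial angles. Gronwall's inequality gives
\[
\|q-Q\|_{L^2(0,\Lambda)}\le C_\Lambda\|q-F(\varphi)\|_{L^2(0,\Lambda)} .
\]
Square this, integrate in $x'$, and use \eqref{defect}.\qed

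\subsection{Proof of Theorem~\ref{thm:genus}}\label{sec:genus}

(a) Since $Y$ is continuous and strictly decreasing, the $n$ jumps divide $(0,\infty)$ into at most $n+1$ intervals on which $q_0(Y(\ka))$ is constant. In each of them, the condition $\ka<|q_0(Y(\ka))|$ defines an initial segment, possibly empty. The first interval starts at $0$. So the genus is finite and at most $n$.

(b) We may assume that $q_0$ is not constant. Exclude those $x$ for which $Y(x,t;|q_0(y)|)=y$ for some $y$ that is rational or a critical point of $q_0$, with $q_0(y)\neq0$. Since $Y$ is strictly increasing in $x$, this excludes a countable set.

We must show that the set $Z=\{\ka>0:|q_0(Y(\ka))|=\ka\}$ is finite. It is compact, because $q_0(Y(0+))\ne0$. Let $k\in Z$ and $y_0=Y(k)$. Then $q_0'(y_0)\ne0$, so $|q_0|$ has an analytic local inverse $y_*(\ka)$. In a small upper half-disc at $k$, put
\[
\Psi(\ka)=\int_k^\ka\sqrt{\ka^2-u^2}\,y_*'(u)\dd u,\qquad v=h-h_0(y_0)-\Re\Psi,\qquad f=2\,\partial v/\partial\ka .
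\]
Here $\Psi$ is $(\ka-k)^{3/2}$ times an analytic function, and $f$ is holomorphic. The density $\nu_0(Y)-\nu_0(y_0)$ is bounded near $k$, and $f$ is its Cauchy integral plus a continuous function. So $f$ has boundary values in $L^2_{loc}$. On the real axis $v$ is absolutely continuous, and
\[
v=h_0(Y)-h_0(y_*),\qquad\Re f=v',\qquad\Im f=-\pi\big(\nu_0(Y)-\nu_0(y_*)\big).
\]
Where $|q_0(Y)|\ge\ka$ we have $v=0$, and $v'=0$ almost everywhere on that set. Where $|q_0(Y)|\le\ka$ we have $\Im f=0$. Thus $f^2$ has real boundary values in $L^1_{loc}$, and it extends analytically across the axis.

If $f\equiv0$, then $Y=y_*$ near $k$. Then $Y$ takes a rational value at a point of $Z$, which was excluded. So on each side of $k$, near $k$, the function $f$ is continuous, nonzero, and either real or imaginary. If it is imaginary, that side contains no point of $Z$. If it is real, then $v$ is strictly monotone, and that side contains at most one point of $Z$. Hence $k$ is isolated, and $Z$ is finite.\qed

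\section{Large time asymptotics: proof of Corollary~\ref{cor:step}}\label{sec:step}

The functions $q^\ep(x,t)=q(x/\ep,t/\ep)$ satisfy Assumption~\ref{ass} with $q_0=c_\pm$ on $\R_\pm$, since $\|q_0^\ep-q_0\|_{L^2}^2=O(\ep)$. At $P=(\xi,1)$, let $k\ge0$ be such that $Y>0$ on $(0,k)$ and $Y<0$ on $(k,\infty)$. The bands are $[0,\min(k,|c_+|)]$, with the sign of $c_+$, and, if $k<c_-$, the interval $[k,c_-]$ with positive sign.

On the bands $h=0$, and off them $\nu=0$. Hence $h=\xi\gamma_\Sigma-\gamma_\Sigma^*$. Moreover, $h$ and $\nu$ are nonnegative on $(0,k)$ and nonpositive on $(k,\infty)$. If $\Sigma=[0,b]$, then
\[
h=\Re\big[(\xi-4\ka^2-2b^2)\sqrt{\ka^2-b^2}\big],\qquad\pi\nu=\frac{\ka(\xi+6b^2-12\ka^2)}{\sqrt{b^2-\ka^2}}\quad(0<\ka<b).
\]
The sign conditions now determine $\xi$ in terms of $k$:
\begin{itemize}
\item If $k=0$, then $b=c_-$ and $\xi\le-6c_-^2$.
\item If $0<k<c$, then $b=c_-$ and $\xi=12k^2-6c_-^2$.
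\item If $c_-<k<|c_+|$, then $b=k$ and $\xi=6k^2$.
\item If $k>\max(c_-,|c_+|)$, then $b=|c_+|$ and $\xi=4k^2+2c_+^2$.
\item If $|c_+|<k<c_-$, then $\Sigma=[0,|c_+|]\cup[k,c_-]$, and $h=C\Re\sqrt{k-\ka}+O(|k-\ka|^{3/2})$ near $k$. If $C\ne0$, then $h$ to the left of $k$ and $\nu$ to the right of $k$ have the same strict sign. So $C=0$. This is the condition $\xi=W_2(c_+,k,c_-)$ computed in \cite[Section 4.1.1]{GM}, where $h$ appears as the imaginary part of the $g$-function.
\end{itemize}
In the last case, $W_2$ increases strictly with $k$, from $12c_+^2-6c_-^2$ to $4c_-^2+2c_+^2$ \cite{Le,GM}. The five ranges of $\xi$ are disjoint. By Theorem~\ref{thm:weak}(c), each remaining value of $k$ occurs for at most one $\xi$. So for all but finitely many $\xi$, the family $\cT(\Sigma,s)$ consists of the translates of $Q_\xi$.

Let $\mathsf m$ be a vague limit point of the measures
\[
\inf_{X_0}\int_0^\Lambda|q^\ep(\xi+\ep X,1)-Q_\xi(X+X_0)|^2\dd X\ \mathrm d\xi .
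\]
By Theorem~\ref{thm:weak}(b), these measures are locally bounded and $\mathsf m$ has no atoms. Inside each region, the family of translates of $Q_\xi$ depends continuously on $\xi$. Theorem~\ref{thm:osc}(b) therefore gives $\mathsf m((\xi-\delta,\xi+\delta))=o(\delta)$ for all but finitely many $\xi$. Hence $\mathsf m=0$. Taking $\ep=1/t$ completes the proof.\qed

\appendix
\section{Global solutions and reduction to Schwartz data}\label{app}

By scaling, take $\ep=1$. Palacios \cite{Pa} proved that \eqref{mkdv} is locally well posed in $\chi+H^s$ for $s>1/2$. The existence time depends only on the $H^s$ norm of $f=q-\chi$, and the solution depends continuously on the data. If $f(0)$ is a Schwartz function, the usual weighted energy estimates \cite{Ka} keep $f$ in the Schwartz class as long as $\|f\|_{H^2}$ stays bounded. We bound this norm on a bounded interval of existence. On that interval, Proposition~\ref{prop:apriori} gives $\int_{-1}^1q^2\le C$.

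Let $\mathcal E$ be one of the conserved densities
\[
q^2,\qquad q_x^2-q^4,\qquad q_{xx}^2-10q^2q_x^2+2q^6,
\]
and let $\mathcal E_0(q)$ be its part without derivatives. The time derivative of $\int(\mathcal E-\mathcal E_0(\chi))$ is a constant, namely the difference of the fluxes at $\mp\infty$. Since $\chi'$ is supported in $[-1,1]$, integration by parts gives
\[
\Big|\frac{\mathrm d}{\mathrm dt}\int\big(\mathcal E-\mathcal E_0(\chi)-\mathcal E_0'(\chi)f\big)\dd x\Big|\le C\Big(1+\int_{-1}^1|q|^3\Big)\le C(1+\|f\|_\infty).
\]
Put $N(t)=1+\int_0^t\|f\|_\infty$. The first density gives $\|f\|_2^2\le CN$. The second, together with $\|f\|_4^4\le\|f\|_2^3\|f_x\|_2$, gives $\|f_x\|_2^2\le CN^3$. Hence $N'=\|f\|_\infty\le CN$. So $\|f\|_{H^1}$ is bounded in terms of $\|f(0)\|_{H^1}$ and the time. The third density then bounds $\|f\|_{H^2}$.

Thus Schwartz solutions are global. By density and the $H^1$ bound, the same holds in $\chi+H^1$, with continuous dependence on the data. Under Assumption~\ref{ass}, we can therefore replace each $q_0^\ep$ by a Schwartz perturbation of $\chi$ while changing the solution by at most $\ep$ in $H^1$ for $0\le t\le1/\ep$. None of our statements is affected by this change.

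\end{document}
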